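\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\RR{\mathbb R}\def\CC{\mathbb C}\def\ZZ{\mathbb Z}
\def\la{\langle}\def\ra{\rangle}
\def\rk{\operatorname{rank}}\def\dist{\operatorname{dist}}
\newcommand\rem{{\medskip\noindent {\em Remark}.}\hspace{2mm}}

\begin{document}
\title{The Hurwitz problem in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hurwitz asked when the product of a sum of $r$ squares and a sum of $s$ squares is a sum of $n$ squares of bilinear forms. We answer this question in every codimension $d=n-s$, once $r$ passes an explicit threshold. A formula then exists if and only if the Radon number of some integer between $s$ and $n$ is at least $r$. Over the reals the threshold is $d+2\log_2d+O(\log\log d)$, which is optimal up to the error term. Over an arbitrary field of characteristic not two it is $2d+O(\log d)$. We also show that for $r>3d$ every real formula is a restriction of a Hurwitz--Radon formula.
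\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
This paper concerns the identities
$$(x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)=z_1^2+\cdots+z_n^2,\qquad r,s\ge1,$$
where the $z_i$ are bilinear in $x$ and $y$, over a field $K$ of characteristic not two. Such an identity is a {\sl formula of size} $[r,s,n]$. It forces $n\ge s$, and we call $d=n-s$ its {\sl codimension}. The problem of finding all possible sizes goes back to Hurwitz in 1898; see \cite{shapiro}.

In codimension zero the answer is the Hurwitz--Radon theorem: a formula of size $[r,m,m]$ exists if and only if $r\le\rho(m)$, the Radon number of $m$. Say that $[r,s,n]$ is {\sl classical} if
$$r\le\rho(m)\quad\text{for some integer } m \text{ with } s\le m\le n.$$
Classical sizes occur over every field, as one sees by setting variables to zero. Other sizes occur too, for example $[3,5,7]$ and $[10,10,16]$.

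Over arbitrary fields, codimensions one and two were treated by Adem, Yuzvinsky and Shapiro (\cite{shapiro}, Chapter 14). Over $\RR$, the topological methods of Berger--Friedland \cite{bf} and Lam--Yiu \cite{ly} reach codimension five. We know of no earlier result determining the sizes for all large $r$ in any higher codimension.

Let $\kappa(d)$ be the least positive even integer $k$ such that $2^{k/2}>2(2k+1)d$. This is a nondecreasing function, and
$$\kappa(d)=2\log_2d+2\log_2\log_2d+O(1).$$

\begin{theorem}\label{main}
Let $d=n-s\ge0$. Suppose that either
\begin{itemize}
\item[(a)] $K$ is formally real and $r>d+\kappa(d)$, or
\item[(b)] $K$ is any field of characteristic not two and $r>2d+\kappa(3d)$.
\end{itemize}
Then a formula of size $[r,s,n]$ exists over $K$ if and only if this size is classical.
\end{theorem}

We also prove that
\begin{itemize}
\item in (a), one cannot replace $\kappa(d)$ by $2\log_2d$,
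\item in each codimension, the nonclassical sizes that occur form finitely many arithmetic series,
\item when $r>3d$, a real formula is itself a restriction of a formula of size $[r,m,m]$ (Theorem \ref{ext}).
\end{itemize}
Shapiro conjectured that the possible sizes do not depend on $K$. Zhang and Zhu \cite{zz} recently disproved this with a formula of size $[12,12,18]$ over $\CC$. Part (b) shows that the conjecture is true for $r>2d+\kappa(3d)$. We do not know whether the coefficient $2$ of $d$ is needed there, and we do not solve the Hurwitz problem below our thresholds.

\smallskip
The proof has two steps. From a general fibre of the multiplication we extract $r-1$ skew operators. They satisfy the Clifford relations up to errors of rank $O(d)$, and the first few satisfy them exactly. These few make the underlying space into a Clifford module with no small nonzero submodule. This is enough to correct all the other operators.

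\subsection{Compositions and Clifford systems}
We write $\la\ ,\ \ra$ for the bilinear form of a quadratic form $q$, with $\la x,x\ra=q(x)$. A formula is a bilinear map $A\times B\to C$, $(a,b)\mapsto ab$, between the standard quadratic spaces of dimensions $r,s,n$, such that $q(ab)=q(a)q(b)$. Polarizing gives
\begin{equation}\label{pol}
\la ab,a'b'\ra+\la ab',a'b\ra=2\la a,a'\ra\la b,b'\ra .
\end{equation}

A {\sl Clifford system} on a nondegenerate quadratic space $M$ is a family of skew operators $\gamma_1,\dots,\gamma_k$ with $\gamma_i\gamma_j+\gamma_j\gamma_i=-2\delta_{ij}$. Over the algebraic closure $\overline K$, it gives a formula of size $[k+1,m,m]$, where $m=\dim M$. For $k$ even, the Clifford algebra over $\overline K$ is a matrix algebra, so the dimension of each of its modules is divisible by $2^{k/2}$.

If $m$ is $2^{4\alpha+\beta}$ times an odd number, with $0\le\beta\le3$, then $\rho(m)=8\alpha+2^\beta$. Thus $r\le\rho(m)$ exactly when $m$ is divisible by a certain power of two, which we denote by $N(r)$. The Hurwitz--Radon theorem holds over every field of characteristic not two, and its formulas can be chosen with integer coefficients (\cite{shapiro}, Chapters 1 and 2).

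\subsection{The $K$-theory condition}
In case (b) we use the following theorem of Dugger and Isaksen (\cite{di}, Theorem 1.1), an algebraic version of a condition of Atiyah. If a formula of size $[r,s,n]$ exists over $K$, and $c=\lfloor (r-1)/2\rfloor$, then
\begin{equation}\label{kth}
2^{c-i+1}\ \text{ divides }\ \binom ni\qquad\text{for } d<i\le c .
\end{equation}
This condition alone is much weaker than Theorem \ref{main}. For the sizes $[\rho(2^t)+1,\,2^t-d,\,2^t]$ it holds whenever $d\ge2$. Our theorem forces $d\ge t-O(\log t)$ over every field.

\section{The Clifford module of a formula}

In this section we fix a formula over $K$ and extend scalars to $\overline K$.

\subsection{Fibres of the multiplication}
Let $a_0\in A$ and $b_0\in B$ satisfy $q(a_0)=q(b_0)=1$, and put
$$z=a_0b_0,\qquad V=a_0^\perp,\qquad T=Ab_0+a_0B,\qquad F=\{v\in A : vb_0\in a_0B\}.$$
Since $a_0B$ has codimension $d$ in $C$, the space $F$ has codimension at most $d$ in $A$. It contains $a_0$. For $v\in F$ define $v^\sharp\in B$ by $vb_0=a_0v^\sharp$, so that $a_0^\sharp=b_0$. The differential of the multiplication at $(a_0,b_0)$ is
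$$g(a,b)=ab_0+a_0b .$$
Its image is $T$, and its kernel consists of the pairs $(v,-v^\sharp)$ with $v\in F$.

For $v\in F\cap V$ and $(a,b)\in V\oplus B$, let
$$g_v(a,b)=vb-av^\sharp-2\la v,a\ra z,\qquad \nu(v)=vv^\sharp+q(v)z .$$
Over $\RR$ these maps amount to the hidden formulas of Lam \cite{lam} and Yiu \cite{yiu}. Landsberg \cite{land} found Clifford modules in a similar way for varieties with degenerate secants; see also \cite{nash}. In our setting there is an error term, given by $\nu(v)$.

\begin{proposition}\label{ident}
Let $v\in F\cap V$ and $y=(a,b)\in V\oplus B$. The vector $\nu(v)$ is isotropic and orthogonal to $T$, and
$$\la g_vy,gy\ra=0,\qquad q(g_vy)=q(v)q(gy)+2\la\nu(v),ab\ra .$$
\end{proposition}

\begin{proof}
From $vb_0=a_0v^\sharp$ we get $q(v^\sharp)=q(v)$ and $\la v^\sharp,b_0\ra=0$. For $a'\in A$ and $b'\in B$, identity \eqref{pol} gives
\begin{align*}
\la vv^\sharp,a_0b'\ra&=-\la vb',vb_0\ra=-q(v)\la z,a_0b'\ra,\\
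\la vv^\sharp,a'b_0\ra&=-\la a_0v^\sharp,a'v^\sharp\ra=-q(v)\la z,a'b_0\ra .
\end{align*}
So $\nu(v)\perp T$. In particular $\la vv^\sharp,z\ra=-q(v)$, whence $q(\nu(v))=0$.

Next, $\la vb,a_0b\ra=\la av^\sharp,ab_0\ra=0$ and $\la z,gy\ra=\la b,b_0\ra$, while
$$\la vb,ab_0\ra=2\la v,a\ra\la b,b_0\ra-\la vb_0,ab\ra,\qquad
\la av^\sharp,a_0b\ra=-\la vb_0,ab\ra .$$
Together these give $\la g_vy,gy\ra=0$.

Finally, we have $\la vb,z\ra=-\la b,v^\sharp\ra$, $\la av^\sharp,z\ra=-\la v,a\ra$ and
$$\la vb,av^\sharp\ra=2\la v,a\ra\la b,v^\sharp\ra-\la vv^\sharp,ab\ra .$$
When we expand $q(g_vy)$, the terms containing $\la v,a\ra$ cancel, and we are left with
$$q(g_vy)=q(v)\big(q(a)+q(b)\big)+2\la vv^\sharp,ab\ra .$$
Since $q(gy)=q(a)+q(b)-2\la z,ab\ra$, the last identity follows.
\end{proof}

\subsection{Contact spaces}
We will twice use a standard fact, familiar from the theory of matrices of bounded rank \cite{flanders}.

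\smallskip\noindent
$(*)$ {\sl If a family of linear maps $\phi_t$, parametrized by a smooth variety, has constant rank, then each derivative of $\phi_t$ sends the kernel of $\phi_t$ into its image.}

\smallskip\noindent
Indeed the kernels form a vector bundle, and one differentiates $\phi_ty_t=0$ for a local section $y_t$. This is valid in every characteristic.

Let $\Omega\subset A\times B$ be the dense open set where $q(a_0)q(b_0)\ne0$ and the differential $g$ has maximal rank. Rescaling $a_0$ and $b_0$ preserves $\Omega$ and does not change $T$, $F$ or $V$, so we may always normalize a chosen point as above. At a point of $\Omega$, fact $(*)$ says that $vb-av^\sharp\in T$ for all $v\in F$, $a\in A$ and $b\in B$. Thus
\begin{equation}\label{inT}
FB\subset T,\qquad AF^\sharp\subset T .
\end{equation}

The next statement is a form of the classical linearity of contact loci. It will remove the error term from Proposition \ref{ident}.

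\begin{proposition}\label{contact}
For a suitable point of $\Omega$ there are subspaces $A'\subset A$ and $B'\subset B$, both of codimension $p\le d$, such that
$$F\subset A',\qquad F^\sharp\subset B',\qquad A'B'\subset T':=A'b_0+a_0B' .$$
\end{proposition}

\begin{proof}
The spaces $T^\perp$ form a vector bundle $\mathcal N$ over $\Omega$. For $u\in C$, let $\beta_u(a,b)=\la u,ab\ra$. Choose a point $(a_0,b_0,u)$ of $\mathcal N$ where the rank $p$ of $\beta_u$ is maximal. Let $A'$ and $B'$ be the left and right kernels of $\beta_u$. By \eqref{inT} they contain $F$ and $F^\sharp$.

A tangent vector $(\dot a,\dot b,\dot u)$ to $\mathcal N$ at this point satisfies
$$\la\dot u,g(a,b)\ra=-\beta_u(a,\dot b)-\beta_u(\dot a,b)\qquad\text{for all } a,b .$$
Here $(\dot a,\dot b)$ is arbitrary, and $\dot u$ may be changed by any element of $T^\perp$. The right hand side runs through all linear forms on $A\oplus B$ that vanish on $A'\oplus B'$. Hence the vectors $\dot u$ fill out $T'^\perp$. By $(*)$, each $\beta_{\dot u}$ vanishes on $A'\times B'$. This means that $A'B'\subset T'$.

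The kernel of $g$ lies in $A'\oplus B'$, so $\dim T'=\dim T-2p\le n-2p$. On the other hand $T'$ contains $a_0B'$, of dimension $s-p$. Therefore $p\le d$.
\end{proof}

\subsection{An approximate Clifford system}
We treat the two cases of Theorem \ref{main} together, with the following notation:
$$\begin{array}{lcc}
 & e & \ell\\
\text{(a) $K$ formally real}\quad & d & \quad r-1-d\\
\text{(b) $K$ arbitrary} & 3d & \quad r-1-2d
\end{array}$$

\begin{proposition}\label{module}
There is a nondegenerate quadratic space $M$ over $\overline K$, with $n-e\le\dim M\le n$, and there are skew operators $J_1,\dots,J_{r-1}$ on $M$, such that the operators
$$J_iJ_j+J_jJ_i+2\delta_{ij}$$
have rank at most $2e$ for all $i,j$, and vanish for $i,j\le\ell$.
\end{proposition}

\begin{proof}
In case (a), the field $K$ is infinite, and we start from a $K$-rational point of $\Omega$. The spaces $T$ and $F\cap V$ are defined over $K$, where $q$ is anisotropic, so they are nondegenerate. For $v\in F\cap V$, Proposition \ref{ident} and \eqref{inT} give $\nu(v)\in T\cap T^\perp=0$. We put $A'=A$, $B'=B$ and $T'=T$.

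In case (b) we take the point and the subspaces of Proposition \ref{contact}. Then $\la\nu(v),ab\ra=0$ for $a\in A'$ and $b\in B'$, because $ab\in T$.

In both cases $g$ maps $E=(A'\cap V)\oplus B'$ onto $T'$, and $g_v$ maps $E$ into $T'$. By Proposition \ref{ident}, for $y,y'\in E$,
$$\la g_vy,gy'\ra=-\la gy,g_vy'\ra,\qquad q(g_vy)=q(v)q(gy).$$
Let $R$ be the radical of $T'$. The first identity shows that $gy\in R$ implies $g_vy\in R$. So the rule $gy\mapsto g_vy$ defines a skew operator $\gamma_v$ on $M=T'/R$. It depends linearly on $v\in F\cap V$, and the second identity gives $\gamma_v^2=-q(v)$.

\smallskip
We now define operators for the other vectors of $V$. Choose a maximal nondegenerate subspace $B_1\subset B'$. Its dimension is $s$ in case (a), and at least $s-2p$ in case (b). In both cases $\dim B_1\ge n-e$. Identify $M$ with a complement to $R$ in $T'$ that contains $a_0B_1$. Thus $m=\dim M$ lies between $n-e$ and $n$. Let $\pi:C\to M$ be the orthogonal projection, and let $\pi'=1-\pi$. For $v\in F\cap V$ and $b\in B_1$ we have $\gamma_v(a_0b)=\pi(vb)$.

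The space $F\cap V$ has codimension at most $d$ in $V$, and is nondegenerate in case (a). So $q$ has rank at least $\ell$ on it, and $V$ has an orthonormal basis $v_1,\dots,v_{r-1}$ with $v_i\in F$ for $i\le\ell$. Put $J_i=\gamma_{v_i}$ for $i\le\ell$. For $i>\ell$, the form $\la\pi(v_ib),a_0b'\ra=\la v_ib,a_0b'\ra$ is skew on $B_1$. Hence the map $a_0b\mapsto\pi(v_ib)$ extends from $a_0B_1$ to a skew operator $J_i$ on $M$.

Let $\Delta=J_iJ_j+J_jJ_i+2\delta_{ij}$. For $b,b'\in B_1$, identity \eqref{pol} gives
$$\la\Delta(a_0b),a_0b'\ra=\la\pi'(v_ib),\pi'(v_jb')\ra+\la\pi'(v_jb),\pi'(v_ib')\ra .$$
This form has rank at most $2(n-m)$. Since $a_0B_1$ has codimension $m-\dim B_1$ in $M$, we obtain
$$\rk\Delta\le2(n-m)+2(m-\dim B_1)\le2e .\qedhere$$
\end{proof}

\section{Correcting approximate Clifford systems}

\subsection{Almost invariant subspaces}
For two subspaces of a finite dimensional vector space, put
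$$\dist(Z,Z')=\dim Z+\dim Z'-2\dim(Z\cap Z').$$
A subspace close to all its translates under a group is close to an invariant one. This principle is due to Wagner \cite{wagner}. Kazhdan and Polishchuk \cite{kp} gave effective versions, for operators as well as subspaces. We need a linear bound, which follows from the usual submodularity argument.

\begin{lemma}\label{median}
Let a finite group $G$ act linearly on a finite dimensional vector space, and let $\Gamma$ be a subspace. There is a $G$-stable subspace $Z$ such that
$$\dist(Z,\Gamma)\le\frac1{|G|}\sum_{h\in G}\dist(\Gamma,h\Gamma).$$
\end{lemma}

\begin{proof}
Let $\phi(Z)$ be the average of $\dist(Z,h\Gamma)$ over $h\in G$. Since $(Z+Z')\cap h\Gamma$ contains $(Z\cap h\Gamma)+(Z'\cap h\Gamma)$, we have
$$\phi(Z+Z')+\phi(Z\cap Z')\le\phi(Z)+\phi(Z').$$
The sum of two minimizers of $\phi$ is therefore a minimizer. So there is a largest one, $Z$, and it is $G$-stable because $\phi$ is $G$-invariant. Then $\dist(Z,\Gamma)=\phi(Z)\le\phi(\Gamma)$.
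\end{proof}

\subsection{The correction}

\begin{proposition}\label{correct}
Let $J_1,\dots,J_{r-1}$ be skew operators on a nondegenerate quadratic space $M$ over $\overline K$. Suppose that the operators $J_iJ_j+J_jJ_i+2\delta_{ij}$ all have rank at most $D$, and vanish for $i,j\le k$, where $k\le r-1$ is even and
$$(2k+1)D<2^{k/2}.$$
Then $M$ carries a Clifford system of $r-1$ operators.
\end{proposition}

\begin{proof}
Write $\gamma_i=J_i$ for $i\le k$. These operators make $M$ a Clifford module, and the dimensions of its submodules are multiples of $2^{k/2}$. An operator that commutes with all the $\gamma_i$, or anticommutes with all of them, has a submodule as its image. So it vanishes if its rank is at most $(2k+1)D$.

Fix $j>k$, and let $\Gamma\subset M\oplus M$ be the graph of $J=J_j$. Put $\hat\gamma_i=\gamma_i\oplus(-\gamma_i)$. Through the products $\pm\hat\gamma_I$, for $I\subset\{1,\dots,k\}$, the group $G$ of signed monomials in the Clifford algebra acts on $M\oplus M$. The element $\hat\gamma_i$ sends the graph of an operator $X$ to the graph of $\sigma_i(X)=-\gamma_iX\gamma_i^{-1}$. The linear maps $\sigma_i$ preserve rank, and $\rk(J-\sigma_iJ)\le D$. Hence $\hat\gamma_I\Gamma$ is the graph of an operator that differs from $J$ in rank at most $|I|D$, and
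$$\dist(\Gamma,\hat\gamma_I\Gamma)\le2|I|D .$$
The average of $|I|$ is $k/2$. So Lemma \ref{median} gives a $G$-stable subspace $Z$ with $\dist(Z,\Gamma)\le kD$.

The intersection of $Z$ with $0\oplus M$ is a submodule of dimension at most $kD$, so it is zero. The projection of $Z$ to the first factor is a submodule of codimension at most $kD$, so it is all of $M$. Thus $Z$ is the graph of an operator $\gamma_j$, and
$$\rk(\gamma_j-J_j)\le kD/2 .$$
Since $Z$ is $G$-stable, $\gamma_j$ anticommutes with $\gamma_1,\dots,\gamma_k$.

The operator $\gamma_j+\gamma_j^*$ also anticommutes with $\gamma_1,\dots,\gamma_k$, and has rank at most $kD$. It is therefore zero, and $\gamma_j$ is skew. Finally, for $i,j>k$ the operator $\gamma_i\gamma_j+\gamma_j\gamma_i+2\delta_{ij}$ commutes with $\gamma_1,\dots,\gamma_k$, and has rank at most $D+2kD$. So it is zero as well.
\end{proof}

\section{The possible sizes}

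\subsection{Proof of Theorem \ref{main}}
We already know that classical sizes occur. Conversely, take a formula of size $[r,s,n]$ and let $k=\kappa(e)$. In both cases the hypothesis says that $k\le\ell$. We apply Proposition \ref{correct}, with $D=2e$, to the operators of Proposition \ref{module}. We get a Clifford system of $r-1$ operators on a space of dimension $m$, where $n-e\le m\le n$. By the Hurwitz--Radon theorem over $\overline K$, it only remains to check that $m\ge s$.

In case (a) this is immediate, since $n-e=s$.

In case (b) we have $\lfloor(r-1)/2\rfloor\ge d+k/2$. By \eqref{kth} with $i=d+1$, the integer
$$\binom n{d+1}=\frac{n(n-1)\cdots(n-d)}{(d+1)!}$$
is divisible by $2^{k/2}$. Let $m'=n-i_0$ be a factor of the numerator with the largest $2$-adic valuation. For $i\ne i_0$, the valuation of the factor $n-i$ is at most that of $i-i_0$. So the product of the other factors has valuation at most that of $i_0!(d-i_0)!$, which divides $(d+1)!$. Hence $2^{k/2}$ divides $m'$. It also divides $m$, and $|m-m'|\le3d<2^{k/2}$. Therefore $m=m'\ge s$. \qed

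\medskip
The following table gives the largest $d$ for which $\kappa(d)\le k$.

\medskip
\begin{center}\begin{tabular}{|c|ccccccccccc|}\hline
$k$ & 12 & 14 & 16 & 18 & 20 & 22 & 24 & 26 & 28 & 30 & 32\\ \hline
$d$ & 1 & 2 & 3 & 6 & 12 & 22 & 41 & 77 & 143 & 268 & 504\\ \hline
\end{tabular}\end{center}

\medskip\noindent {\sl Example}. In codimension $100$, only classical sizes occur for $r\ge129$ over $\RR$, and for $r\ge233$ over any field of characteristic not two.

\medskip
Let $r*_Ks$ denote the least $n$ for which a formula of size $[r,s,n]$ exists over $K$.

\begin{corollary}
Let $N=N(r)$. If $K$ is formally real, then for all $r$ and $s$,
$$r*_Ks=N\lceil s/N\rceil\qquad\text{or}\qquad r*_Ks\ge r+s-\kappa(r).$$
Over any $K$, we have $r*_K(jN-d)=jN$ whenever $j\ge1$, $d\ge0$ and $2d+\kappa(3d)<r$.
\end{corollary}

\begin{proof}
The least $n$ for which $[r,s,n]$ is classical is $N\lceil s/N\rceil$. If $n<r+s-\kappa(r)$, then hypothesis (a) holds, since $\kappa$ is nondecreasing. This proves the first claim. For the second, hypothesis (b) holds in every codimension at most $d$, and $d<r\le N$.
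\end{proof}

\subsection{Series of nonclassical sizes}
The direct sum of a formula with one of size $[r,N,N]$, where $N=N(r)$, has the same codimension. Each formula therefore generates a series of sizes
$$[r,\;s+jN,\;n+jN],\qquad j\ge0,$$
which are either all classical or all nonclassical. For a given $d$, Theorem \ref{main} leaves finitely many $r$ for which a nonclassical size can occur. For each of them there are finitely many classes of $s$ modulo $N$. Taking the least $s$ that occurs in each class, we obtain:

\begin{corollary}
For given $K$ and $d$, the nonclassical sizes of formulas of codimension $d$ over $K$ form finitely many series.
\end{corollary}

\rem Let $t\ge4$, and exchange the two factors in a Hurwitz--Radon formula. We get a formula of size $[2^t,\rho(2^t),2^t]$ over $\ZZ$. This size is not classical, because $\rho(m)\le\rho(2^t)<2^t$ for $m\le2^t$. Here
$$r=d+\rho(2^t)\ge d+2t>d+2\log_2d .$$
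So the threshold in Theorem \ref{main}(a) is optimal up to $O(\log\log d)$. The series generated by this formula shows that the same is true for arbitrarily large $s$.

\section{Beyond sizes: extending real formulas}

Over $\RR$ we can describe the formulas themselves, in a range with no logarithmic term. In codimensions one and two, extension theorems are due to Adem (see \cite{shapiro}, Chapter 14) and to Gauchman and Toth \cite{gt}. Call a formula {\sl full} if the products $ab$ span $C$. A real formula can always be made full by shrinking $C$, which does not increase $d$.

\begin{theorem}\label{ext}
Every full real formula of size $[r,s,n]$ with $r>3(n-s)$ is the restriction of a formula of size $[r,n,n]$ to a subspace of the second factor.
\end{theorem}

\begin{proof}
We may assume that $d\ge1$. For $c\in C$, let $A_c=\{a : c\perp aB\}$.

We first show that $\dim A_c\le d$ if $c\ne0$. Suppose not, and take any unit vectors $a_0$ and $b_0$. The space $F$ of \S2.1 has codimension at most $d$, so it contains a nonzero vector $a=\lambda a_0+v$ of $A_c$, with $v\in F\cap V$. The real vector $\nu(v)$ is isotropic by Proposition \ref{ident}, hence zero. Thus
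$$a(\lambda b_0-v^\sharp)=q(a)\,a_0b_0,$$
and $c\perp a_0b_0$. As $a_0$ and $b_0$ were arbitrary, this contradicts fullness.

Now let $c$ be a nonzero vector of $C\otimes\CC$, and define $A_c\subset A\otimes\CC$ in the same way, using the bilinear form. The real vectors of $A_c$ form a space of dimension at least $2\dim A_c-r$. They lie in both $A_{\operatorname{Re}c}$ and $A_{\operatorname{Im}c}$. Therefore
\begin{equation}\label{small}
\dim A_c\le(r+d)/2<r-d .
\end{equation}

Fix a unit vector $a_0$, identify $B$ with $a_0B$, and write $C=B\oplus P$ orthogonally. For $v\in V=a_0^\perp$, multiplication by $v$ has components $J_v:B\to B$ and $X_v^*:B\to P$, where $X_v:P\to B$. The operator $J_v$ is skew, and
$$X_vX_v^*=J_v^2+q(v).$$
Let us complexify. For a nonzero $c\in P\otimes\CC$, we have $X_vc=0$ exactly when $v\in A_c$. Since $a_0\in A_c$, these $v$ form a space of dimension at most $r-d-2$, by \eqref{small}. The line $\CC c$ depends on $d-1$ parameters. So $X_v$ is injective outside a closed set of dimension at most $r-3$, which has codimension at least two in $V\otimes\CC$.

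Where $X_v$ is injective, its image is that of $J_v^2+q(v)$, and is therefore stable under $J_v$. There we can write
$$J_vX_v=X_vI_v$$
for a unique operator $I_v$ on $P\otimes\CC$. The map $v\mapsto I_v$ is regular outside codimension two and homogeneous of degree one, so it is linear. It is real by uniqueness.

Since $J_v$ commutes with $X_vX_v^*$, the operator $X_vI_vX_v^*=J_vX_vX_v^*$ is skew. Hence so is $I_v$. Moreover $X_v(I_v^2+q(v))=X_vX_v^*X_v$, so $I_v^2+q(v)=X_v^*X_v$. These identities say that
$$\gamma_v=\begin{pmatrix}J_v&-X_v\\ X_v^*&-I_v\end{pmatrix}$$
is a skew operator on $C$ with square $-q(v)$. The map $(\lambda a_0+v,c)\mapsto\lambda c+\gamma_vc$ is the required extension.
\end{proof}

\noindent {\sl Examples}.

1. The formula of size $[16,9,16]$ has $d=7$ and does not extend. So the hypothesis $r>3d$ cannot be replaced by $r>2d+1$.

2. Theorem \ref{ext} fails over $\CC$. Take a formula of size $[r,m,m]$ with $r\ge5$, and surjections $\alpha:A\to\CC^2$ and $\beta:B\to\CC^2$. Add the orthogonal component $\alpha(a)\otimes\beta(b)$, where $\CC^2\otimes\CC^2$ carries the determinant form. This gives a formula of size $[r,m,m+4]$.

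A nonzero linear combination of the old components is a bilinear form with totally isotropic left kernel, so its rank is at least $r/2>2$. A combination of the new components has rank at most $2$. The new formula is therefore full, although $\rho(m+4)=4<r$. Isotropic components of this kind are the reason for Proposition \ref{contact}.

\end{document}
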